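\documentclass{amsart}

\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\z}{\mathbb Z}
\newcommand{\zhat}{\widehat{\mathbb Z}}
\newcommand{\zp}{{\mathbb Z}_p}
\newcommand{\qp}{{\mathbb Q}_p}
\newcommand{\fp}{{\mathbb F}_p}
\newcommand{\op}{{\mathcal O}}
\newcommand{\kp}{\kappa}
\newcommand{\ip}{{\mathfrak m}}
\newcommand{\ipalg}{\ip^\mathrm{alg}}
\newcommand{\dif}{{\mathfrak d}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\bC}{\mathbf C}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}[thm]{Main Theorem}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title{An isogeny theorem for $p$-adic dynamical systems}
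\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Tate, a formal group of finite height over a $p$-adic integer ring is determined by the Galois module of its torsion points. We prove a counterpart for noninvertible power series, with no group law and no commuting series assumed. Suppose that two such series, one of them with inseparable reduction, have backward orbits that generate the same field at every level. We show that the orbits are linked by a compatible chain of analytic correspondences of bounded degree. The chain is periodic, so that the two systems are isogenous, unless both carry a formal group at the boundary of the disc. The statement fails for every series with separable reduction. As an application, if the linear coefficient of a series is a uniformizer and each root of its iterates generates a Galois extension, then the Galois group acts through power series and the series is an endomorphism of a formal group.
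\end{abstract}

\maketitle

\section{Introduction}
The backward orbits of a noninvertible $p$-adic power series take the place, in Lubin's theory of nonarchimedean dynamical systems \cite{Lubin}, of the Tate module of a formal group. Tate proved that every Galois-equivariant homomorphism between Tate modules comes from a homomorphism of the formal groups \cite{Tate}. His argument rests on the group law, and the backward orbits of a general series form only a set with a Galois action. The purpose of this paper is to show that this set nevertheless remembers the series, and to say exactly when it does.

\subsection{Notation and motivation}
Let $F$ be a finite extension of $\qp$ with ring of integers $\op$, uniformizer $\varpi$, and residue field $\kp$. Let $v$ be the valuation of $F^\mathrm{alg}$ with $v(\varpi)=1$, and let $\ipalg$ be the set of elements of positive valuation. A bar denotes reduction mod $\varpi$, and $f^{\circ n}$ is the $n$-th iterate of $f$. Put
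$$\cS=\{f\in x\op[\![x]\!] \mid 2\leq \ord_x(\bar f)<\infty\}.$$
For $f\in\cS$ write $\bar f=\varphi^q$, where $q$ is a power of $p$ and $\varphi'\neq0$, and put $d=\ord_x(\bar f)$ and $m=\ord_x(\varphi)$, so that $d=mq$. We call $\bar f$ {\sl inseparable} if $q>1$, and {\sl purely inseparable} if $m=1$. A sequence $\{\pi_n\}_{n\geq0}$ in $\ipalg$ is {\sl $f$-consistent} if $f(\pi_{n+1})=\pi_n$ for all $n$ and some $\pi_n$ is nonzero. The base point $\pi_0$ is arbitrary. The set of roots in $\ipalg$ of the iterates of $f$ is denoted by $\Lambda_f$.

A {\sl curve} is an irreducible $\Phi\in\op[\![x,y]\!]$ for which $\bar\Phi(x,0)$ and $\bar\Phi(0,y)$ are nonzero; their orders form its {\sl bidegree}. Its zero set is a finite correspondence from the open unit disc to itself. The map $(f,g)$ carries a curve $\Phi_1$ onto a curve $\Phi_0$ when $\Phi_1$ divides $\Phi_0(f(x),g(y))$. A periodic curve is thus a many-valued form of an isogeny from $f$ to $g$ in the sense of Li \cite{Li}.

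Formal groups will enter as follows. Let $\cE$ be the completion of the fraction field of $\op[\![x]\!]$ for the $\varpi$-adic valuation. Its ring of integers $\op_\cE$ has residue field $\kp(\!(x)\!)$. If $\bar f$ is inseparable, set
$$\ell_f(t)=\lim_{n\to\infty}\frac{f^{\circ n}(x+t)-f^{\circ n}(x)}{(f^{\circ n})'(x)}\qquad\mathrm{and}\qquad M_f(s,t)=\ell_f^{\circ-1}\big(\ell_f(s)+\ell_f(t)\big).$$
The limit exists in $\cE[\![t]\!]$ (Lemma \ref{lemma:log}); it is Lubin's logarithm, formed at a generic point of the boundary instead of at $0$. We say that $f$ has a {\sl formal group at the boundary} if $M_f$ has coefficients in $\op_\cE$.

Our point of departure is the following theorem of Sarkis and Specter \cite{SS}, which builds on \cite{Sarkis}.

\begin{thm}\label{thm:SS}
Let $F=\qp$, and let $f\in\cS$ have $d=p$ and $v(f'(0))=1$. Suppose $f$ commutes with an invertible $u\in x\zp[\![x]\!]$ such that $v(u'(0)-1)$ is $1$ if $p>2$ and $2$ if $p=2$. If $\qp(\pi)/\qp$ is Galois for all $\pi\in\Lambda_f$, then $f$ is an endomorphism of a formal group over $\zp$.
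\end{thm}

In their setting a Galois automorphism is given by some power series at each level of the tower, and the difficulty is to find one series that serves at all levels. When $f$ lifts a power of Frobenius, this can be done by methods that go back to Coleman \cite{Coleman}. Berger \cite{Berger:Iter} extended Coleman power series to towers defined by polynomial Frobenius lifts. Cais and Davis \cite{CD} attached a canonical power series ring to the tower of a Frobenius lift, and Poyeton \cite{Poy1,Poy2} used that ring to find a formal group when the tower is Galois. These are the closest results to ours. They depend on the field of norms \cite{Win}, which requires an arithmetically profinite tower and so is unavailable already for $f=x^{2p}$ with $p$ odd. Over number fields, the isogeny problem for preimage trees of polynomials has been studied by Peng and Tucker \cite{PT}, who prove a non-isomorphism theorem assuming the $abc$ and Vojta conjectures.

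We prove the following.

\begin{mainthm}\label{thm:main}
Let $f,g\in\cS$ with $\bar f$ inseparable. Let $\{\pi_n\}$ be $f$-consistent and $\{\rho_n\}$ be $g$-consistent, and suppose $F(\pi_n)=F(\rho_n)$ for all large $n$.
\begin{enumerate}
\item There are curves $\Phi_n$ of bounded bidegree such that, for all $n\geq0$,
$$\Phi_n(\pi_n,\rho_n)=0\qquad\mathrm{and}\qquad \Phi_{n+1}\mid\Phi_n(f(x),g(y)).$$
\item If the sequence $\{\Phi_n\}$ cannot be chosen periodic, then $\bar f$ and $\bar g$ are purely inseparable, and $f$ and $g$ have formal groups of finite height at the boundary. If in addition $f'$ has no zero in $\ipalg$, then $f$ is an endomorphism of a formal group over $\op$.
\end{enumerate}
\end{mainthm}

A periodic curve forces a relation $f'(0)^i=g'(0)^j$ with $i,j>0$ (Lemma \ref{lemma:mult}). So the exception in (2) does occur: take $f=(1+x)^p-1$, $g=(1+x)^{p(1+p)}-1$, and $1+\rho_n=(1+\pi_n)^{(1+p)^{-n}}$. The hypothesis on $\bar f$ is also necessary, since in the separable case the tail of the tower sees nothing but $\bar f$.

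\begin{prop}\label{prop:separable}
Let $f\in\cS$ with $\bar f'\neq0$, and let $\{\pi_n\}$ be $f$-consistent. For every $g\in\cS$ with $\bar g=\bar f$ there is a $g$-consistent sequence $\{\rho_n\}$ with $F(\pi_n)=F(\rho_n)$ for all large $n$. For all but countably many values of $g'(0)$, the map $(f,g)$ has no periodic curve.
\end{prop}

When the linear coefficients are uniformizers, the curves are graphs, and the Main Theorem becomes a description of all isomorphisms between the Galois sets $\Lambda_f$.

\begin{cor}\label{cor:trees}
Let $f,g\in\cS$ with $v(f'(0))=v(g'(0))=1$ and $\bar f$ inseparable. There is a Galois-equivariant bijection $\iota:\Lambda_f\to\Lambda_g$ with $\iota\circ f=g\circ\iota$ if and only if
$$g=h\circ u\circ f\circ h^{\circ-1}$$
for some invertible $h,u\in x\op[\![x]\!]$ with $u\circ f=f\circ u$. Given $\iota$, one can choose $h$ and $u$ so that $\iota=h\circ u^{\circ-n}$ on the roots of $f^{\circ n}/f^{\circ(n-1)}$ for all $n\geq1$.
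\end{cor}

This removes from Theorem \ref{thm:SS} the series $u$, the restriction on the height, and the restriction on the base field.

\begin{cor}\label{cor:galois}
Let $f\in\cS$ with $v(f'(0))=1$, and suppose $F(\pi)/F$ is Galois for all $\pi\in\Lambda_f$. Then $\Gal(F(\Lambda_f)/F)$ is abelian, each of its elements acts on $\Lambda_f$ as a series in $x\op[\![x]\!]$ commuting with $f$, and $f$ is an endomorphism of a formal group over $\op$.
\end{cor}

The last assertion uses the special case $g=u\circ f$ of the Main Theorem, where $u$ commutes with $f$. That case (Corollary \ref{cor:lubin}) is Lubin's conjecture for series in $\cS$ whose iterates have simple roots; see \cite{Specter,Berger:Nads,Deb} for work on this conjecture.

\begin{remark}\label{remark:plan}{\rm
The proof has two halves. In Section \ref{sec:curves} we show that a chain of curves over $\kp$ passing close to the points $(\pi_n,\rho_n)$ lifts to a chain over $\op$ passing through them. We find such a chain when $m=1$, and also when the points stay close to some fixed curve over $\kp$. If they do not, we call the sequences generic. In Section \ref{sec:generic} we view a generic pair of sequences as a generic point of the bidisc, in the manner of Dwork. The Galois action identifies the residue discs of its two coordinates, and moving one coordinate while fixing the other produces the translations of a formal group. That formal group is then used to show that $m=1$.}
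\end{remark}

\section{Consistent sequences and curves}\label{sec:curves}

Let $f\in\cS$, let $\{\pi_n\}$ be $f$-consistent, and put $K_n=F(\pi_n)$, with ring of integers $\op_n$ and normalized valuation $v_{K_n}$. The first lemma is standard; compare \cite[\S2]{Poy2}.

\begin{lemma}\label{lemma:totram}
We have $v(\pi_n)\to0$. For large $n$, the extension $K_{n+1}/K_n$ is totally ramified of degree $d$, and $v_{K_n}(\pi_n)$ does not depend on $n$.
\end{lemma}

\begin{proof}
Since $v(\pi_n)\geq\min\{1+v(\pi_{n+1}),\,dv(\pi_{n+1})\}$, the valuations tend to $0$, and then $v(\pi_n)=dv(\pi_{n+1})$ for large $n$. By Weierstrass preparation $[K_{n+1}:K_n]\leq d$. So the positive integers $v_{K_n}(\pi_n)$ are eventually nonincreasing, hence eventually constant, and from then on the ramification index is $d$.
\end{proof}

Until Section \ref{sec:proof} we assume the hypotheses of the Main Theorem. We also assume that every $K_n/F$ is totally ramified, which by the lemma holds after a finite unramified extension of $F$. The index $n$ is understood to be large, and $o(1)$ refers to $n\to\infty$.

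\subsection{The different of $K_n$}
Let $e_n=[K_n:F]$, let $w_n$ be a uniformizer of $K_n$, and write
$$\pi_n=P_n(w_n),\qquad\rho_n=Q_n(w_n)$$
with polynomials $P_n,Q_n$ over $\op$ of degree less than $e_n$. Their reductions have orders $a=v_{K_n}(\pi_n)$ and $b=v_{K_n}(\rho_n)$. The next lemma says that $\pi_n$ is almost as good as a uniformizer.

\begin{lemma}\label{lemma:almost} The following hold.
\begin{enumerate}
\item For fixed $j$, we have $v(\sigma\pi_n-\pi_n)=v(\sigma w_n-w_n)+o(1)$, uniformly in the embeddings $\sigma\neq1$ of $K_n$ over $K_{n-j}$.
\item $v(P_n'(w_n))=o(1)$.
\item If $z=\sum_{i<d}c_i\pi_{n+1}^i$ with $c_i\in K_n$, then $v(c_i)\geq v(z)-o(1)$, uniformly in $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
The series $f^{\circ j}(x)-\pi_{n-j}$ is a unit times the minimal polynomial of $\pi_n$ over $K_{n-j}$. In $f^{\circ j}(\pi_n+t)-\pi_{n-j}$, the coefficient of $t^i$ is divisible by $\varpi$ for $i<q^j$, and has valuation $o(1)$ for $i=q^j$. From the Newton polygon,
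\begin{equation}\label{eq:cluster}
v(\sigma\pi_n-\pi_n)\geq \frac1{2q^j}\quad\text{for exactly $q^j$ embeddings $\sigma$ over $K_{n-j}$,}
\end{equation}
and $v(\sigma\pi_n-\pi_n)=o(1)$ for the others.

Fix $j$ with $q^j>a$, and put $\epsilon=1/(2aq^j)$. The polynomial $P_n-\pi_n$ has $a$ roots in $\ipalg$, and for each $\sigma$ in (\ref{eq:cluster}) one of them, say $w$, satisfies $v(\sigma w_n-w)\geq\epsilon$. Two different $\sigma$ must share the same $w$. So the different of $K_n/K_{n-j}$ has valuation at least $\epsilon$, and therefore $v(\dif_{K_n/F})\to\infty$.

On the other hand $\beta_n=v(P_n'(w_n))$ is bounded. Indeed, the nonzero terms of $P_n'(w_n)$ have distinct valuations, and the one coming from $w_n^a$ has valuation at most $v(a)+1$. Now put
\begin{equation}\label{eq:gamma}
\gamma_n=v(f'(\pi_n))-v(\dif_{K_n/K_{n-1}})=\sum_{\sigma\neq1}v\Big(\frac{\sigma\pi_n-\pi_n}{\sigma w_n-w_n}\Big),
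\end{equation}
where $\sigma$ runs over embeddings over $K_{n-1}$. Each summand is nonnegative. The module $\Omega_{\op_n/\op}$ is generated by $dw_n$ and has annihilator $\dif_{K_n/F}$. Its quotient by $dw_{n-1}$ is $\Omega_{\op_n/\op_{n-1}}$, so $dw_{n-1}=c\,dw_n$ with $v(c)=v(\dif_{K_n/K_{n-1}})$. The relation $d\pi_{n-1}=f'(\pi_n)d\pi_n$ gives
$$cP_{n-1}'(w_{n-1})\equiv f'(\pi_n)P_n'(w_n)\quad\mathrm{mod}\;\dif_{K_n/F}.$$
The left side is not in $\dif_{K_n/F}$, because $\beta_{n-1}<v(\dif_{K_{n-1}/F})$. Hence $\gamma_n=\beta_{n-1}-\beta_n$. As all these numbers are nonnegative, $\gamma_n\to0$.

The sum in (\ref{eq:gamma}), taken over embeddings over $K_{n-j}$, equals $\gamma_n+\cdots+\gamma_{n-j+1}$. This proves (1). By (1) and (\ref{eq:cluster}) there is a $\sigma\neq1$ over $K_{n-1}$ with $v(\sigma w_n-w_n)\geq1/(3q)$. Its quotient in (\ref{eq:gamma}) has valuation $o(1)$ and is congruent to $P_n'(w_n)$ mod $\sigma w_n-w_n$, which proves (2). Finally, the conductor of $\op_n[\pi_{n+1}]$ in $\op_{n+1}$ is $f'(\pi_{n+1})\dif_{K_{n+1}/K_n}^{-1}$ by \cite[III, \S6]{Serre}. Scaling $z$ by an element of $K_n$, we get $v(c_i)\geq v(z)-\gamma_{n+1}-1/e_n$.
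\end{proof}

\begin{cor}\label{cor:symmetric}
The integers $d$, $q$, $m$ are the same for $g$ as for $f$. In particular, our hypotheses are symmetric in $f$ and $g$.
\end{cor}

\begin{proof}
For $d$ this is Lemma \ref{lemma:totram}. We have $v(g'(\rho_n))\geq v(\dif_{K_n/K_{n-1}})\geq1-\gamma_n$, so $\bar g'=0$ and Lemma \ref{lemma:almost} applies to $g$. By that lemma and (\ref{eq:cluster}), $q$ is the number of conjugates $w$ of $w_n$ over $K_{n-1}$ with $v(w-w_n)\geq1/(3d)$, whether it is computed from $f$ or from $g$.
\end{proof}

\subsection{Lifting curves from $\kp$}
For $A\in\kp[\![x,y]\!]$ with lift $\tilde A\in\op[\![x,y]\!]$, let
$$v_n(A)=\min\{1,\,v(\tilde A(\pi_n,\rho_n))\}.$$
Then $v_{n+1}(A(\bar f,\bar g))=v_n(A)$, where $A(\bar f,\bar g)$ means $A(\bar f(x),\bar g(y))$. Power series rings over $\kp$ and $\op$ carry their profinite topologies, and $\zhat$ is the profinite completion of $\z$.

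A {\sl residual chain} is a continuous family $\{\bar\Phi_\nu\}_{\nu\in\zhat}$ of irreducible distinguished polynomials in $\kp[\![x]\!][y]$, different from $y$ and all of the same degree $N$, with the following properties.
\begin{itemize}
\item[(a)] $\bar\Phi_{\nu+1}$ divides $\bar\Phi_\nu(\bar f,\bar g)$. Thus $(x,y)\mapsto(\bar f,\bar g)$ embeds the field $E_\nu=\kp(\!(x)\!)[y]/(\bar\Phi_\nu)$ in $E_{\nu+1}$, as a subfield of index $d$.
\item[(b)] The elements $1,x,\dots,x^{d-1}$ form a basis of $E_{\nu+1}$ over $E_\nu$.
\item[(c)] $\liminf_n v_n(\bar\Phi_n)>0$.
\end{itemize}
The image of $E_\nu$ consists of $p$-th powers, so (b) implies that $x$ is not a $p$-th power in $E_{\nu+1}$. Hence every $\bar\Phi_\nu$ is separable in $y$.

\begin{lemma}\label{lemma:agreement}
Given a residual chain, let $\{A_\nu\}$ be a continuous family in $\kp[\![x]\!][y]$ of degree less than $N$. If $\liminf_n v_n(A_n)>0$, then $A_\nu=0$ for all $\nu$.
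\end{lemma}

\begin{proof}
The norm $R_\nu\in\kp[\![x]\!]$ of $A_\nu\in E_\nu$ is continuous in $\nu$ and lies in the ideal $(A_\nu,\bar\Phi_\nu)$. So $\liminf v_n(R_n)>0$, and $\ord_x(R_n)\to\infty$ because $v(\pi_n)\to0$. Every $\nu$ is a limit of integers $n\to\infty$, so $R_\nu=0$.
\end{proof}

\begin{prop}\label{prop:lift}
A residual chain lifts to a continuous family of distinguished polynomials $\Phi_\nu\in\op[\![x]\!][y]$ such that $\Phi_{\nu+1}\mid\Phi_\nu(f,g)$ for all $\nu$ and $\Phi_n(\pi_n,\rho_n)=0$ for all $n\geq0$. If the chain is periodic, so is the lift.
\end{prop}

\begin{proof}
Series over $\kp$ will be lifted coefficientwise by Teichm\"uller representatives. Suppose that for some $k\geq1$ we have a continuous family of distinguished lifts for which Weierstrass division gives
\begin{equation}\label{eq:division}
\Phi_\nu(f,g)=\Psi_\nu\Phi_{\nu+1}+\varpi^kr_\nu,\qquad r_\nu\in\op[\![x]\!][y],\quad\deg_y r_\nu<N.
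\end{equation}
For $k=1$ this holds by (a). The remainder $r_\nu$ is continuous in $\nu$. Since $\bar\Phi_\nu(\bar f,\bar g)$ is a $p$-th power, it is divisible by $\bar\Phi_{\nu+1}^2$, and so
\begin{equation}\label{eq:cofactor}
\Psi_\nu\in(\varpi,\Phi_{\nu+1}).
\end{equation}
We will change the $\Phi_\nu$ by multiples of $\varpi^k$ so that (\ref{eq:division}) holds for $k+1$.

By (c), fix $0<\epsilon\leq1$ and $n_0$ with $v_n(\bar\Phi_n)\geq\epsilon$ for $n\geq n_0$. Put $u_n=v(\Phi_n(\pi_n,\rho_n))$. By (\ref{eq:division}) and (\ref{eq:cofactor}), $u_n\geq\min\{u_{n+1}+\epsilon,k\}$. Iterating,
\begin{equation}\label{eq:close}
u_n\geq k\qquad\text{for all }n\geq n_0.
\end{equation}
Using (\ref{eq:division}) once more, $r_n(\pi_{n+1},\rho_{n+1})$ differs from $\varpi^{-k}\Phi_n(\pi_n,\rho_n)\in\op_n$ by an element of valuation at least $\epsilon$.

We claim that $\bar r_\nu$ lies in the subfield $E_\nu$ of $E_{\nu+1}$. The ring $\kp[\![x]\!][y]/(\bar\Phi_{\nu+1})$ is free over $\kp[\![\bar f]\!]$ on the $x^iy^j$ with $i<d$ and $j<N$. By (b), the elements $x^i\bar g(y)^j$ in the same range are independent. Cramer's rule gives
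$$\Delta_\nu(\bar f)\,\bar r_\nu\equiv\sum_{i<d}x^iA_{i,\nu}(\bar f,\bar g)\quad\mathrm{mod}\;\bar\Phi_{\nu+1},$$
where $0\neq\Delta_\nu\in\kp[\![x]\!]$, the $A_{i,\nu}\in\kp[\![x]\!][y]$ have degree less than $N$, and all are continuous in $\nu$. Take $\nu=n$ and evaluate at $(\pi_{n+1},\rho_{n+1})$. We find that $\sum_i\pi_{n+1}^i\tilde A_{i,n}(\pi_n,\rho_n)$ differs from an element of $\op_n$ by an element of valuation at least $\epsilon$. Lemma \ref{lemma:almost}(3) gives $v_n(A_{i,n})\geq\epsilon-o(1)$ for $i\geq1$, so these $A_{i,\nu}$ vanish by Lemma \ref{lemma:agreement}. Thus $\bar r_\nu=A_\nu(\bar f,\bar g)$ in $E_{\nu+1}$, where $A_\nu=A_{0,\nu}/\Delta_\nu\in\kp(\!(x)\!)[y]$.

Next we show that the coefficients of $A_\nu$ have no poles. For this we lift orbits to Witt vectors by contraction, as is done for Frobenius lifts in \cite{CD,Poy2}. Let $\bC$ be the completed algebraic closure of $\kp(\!(x)\!)$, and let $W=\op\otimes_{W(\kp)}W(\op_\bC)$. This ring is $\varpi$-torsion free and $(\varpi,[x])$-adically complete, and $W/\varpi W=\op_\bC$. Choose $\xi_0=x,\xi_1,\xi_2,\dots$ in the maximal ideal of $\op_\bC$ with $\bar f(\xi_{j+1})=\xi_j$. By (b), each of the $N$ distinct roots $\eta_0$ of $\bar\Phi_\nu(x,y)$ begins a sequence with $\bar g(\eta_{j+1})=\eta_j$ and $\bar\Phi_{\nu+j}(\xi_j,\eta_j)=0$. Since $f'$ and $g'$ are divisible by $\varpi$, the limits
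$$X_j=\lim_{i\to\infty}f^{\circ i}([\xi_{j+i}]),\qquad Y_j=\lim_{i\to\infty}g^{\circ i}([\eta_{j+i}])$$
exist $\varpi$-adically. They lift $\xi_j$ and $\eta_j$, and satisfy $f(X_{j+1})=X_j$ and $g(Y_{j+1})=Y_j$. The argument for (\ref{eq:close}) shows that every $\Phi_{\nu+j}(X_j,Y_j)$ lies in $\varpi^kW$. By (\ref{eq:division}), $\varpi^{-k}\Phi_\nu(X_0,Y_0)$ then reduces to $\bar r_\nu(\xi_1,\eta_1)=A_\nu(x,\eta_0)$. Consider
$$D(y)=\Phi_\nu(X_0,y)-\prod_{\eta_0}(y-Y_0)\in W[y].$$
It has degree less than $N$, and its values at the $N$ points $Y_0$ lie in $\varpi^kW$. These points are distinct mod $\varpi$ and $\op_\bC$ is a domain, so dividing by $\varpi$ repeatedly shows that $D\in\varpi^kW[y]$. The reduction of $\varpi^{-k}D$ agrees with $A_\nu$ at $N$ points, hence equals it. So the coefficients of $A_\nu$ lie in $\op_\bC\cap\kp(\!(x)\!)=\kp[\![x]\!]$.

The order of $\Delta_\nu$ is bounded by compactness, so $A_\nu$ is continuous in $\nu$. Replace each $\Phi_\nu$ by $\Phi_\nu-\varpi^k\tilde A_\nu$. By (\ref{eq:cofactor}) and the choice of $A_\nu$, the new family satisfies (\ref{eq:division}) with $k+1$ in place of $k$. In the limit we have $\Phi_{\nu+1}\mid\Phi_\nu(f,g)$. By (\ref{eq:close}), $\Phi_n(\pi_n,\rho_n)=0$ for $n\geq n_0$, and divisibility gives the same for smaller $n$. Each step preserves a period of the family.
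\end{proof}

\subsection{Curves over $\kp$}
Call the pair of sequences {\sl generic} if $\liminf_n v_n(A)=0$ for every nonzero $A\in\kp[\![x,y]\!]$.

\begin{prop}\label{prop:nongeneric}
If the pair is not generic, then there is a periodic residual chain.
\end{prop}

\begin{proof}
Let $A\neq0$ have $\liminf v_n(A)>0$. For some $\epsilon>0$ and all large $n$, an irreducible factor $\bar\Phi_n$ of $A$ has $v_n(\bar\Phi_n)\geq\epsilon$. It is not associate to $x$ or $y$, and we normalize it to be a distinguished polynomial in $y$. Two coprime elements of $\kp[\![x,y]\!]$ generate an ideal containing a power of $x$. So they cannot both have $v_n$ bounded away from $0$ along the same infinite set of $n$.

As $A$ has finitely many factors, it follows that $\bar\Phi_{n+1}$ divides $\bar\Phi_n(\bar f,\bar g)$ for large $n$. The preimage of $(\bar\Phi_{n+1})$ under substitution of $(\bar f,\bar g)$ is then a prime that contains $\bar\Phi_n$ but not $x$, so it is $(\bar\Phi_n)$. Thus $\bar\Phi_{n+1}$ determines $\bar\Phi_n$. A sequence in a finite set with this property is periodic, and we extend it periodically to $\zhat$.

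Suppose $\bar\Phi_{\nu+1}$ divides $\sum_{i<d}x^iA_i(\bar f,\bar g)$ with $A_i\in\kp[\![x,y]\!]$. Lemma \ref{lemma:almost}(3) gives $v_n(A_i)\geq\epsilon-o(1)$ for $n$ congruent to $\nu$ modulo the period, so $\bar\Phi_\nu\mid A_i$. Therefore $1,\dots,x^{d-1}$ are independent over $E_\nu$. Comparing degrees over $\kp(\!(\bar f)\!)$ gives $\deg\bar\Phi_{\nu+1}\geq\deg\bar\Phi_\nu$. By periodicity the degree is constant, and (b) holds.
\end{proof}

Define a ring endomorphism of $\kp[\![x,y]\!]$ by
$$\Theta(A)=A(\bar f,\bar g)^{1/q}.$$
It preserves $\kp[\![x]\!]$, and $\Theta(x)=\varphi$.

\begin{prop}\label{prop:pure}
If $m=1$, then there is a residual chain.
\end{prop}

\begin{proof}
We use the construction of the field of norms. By (\ref{eq:cluster}) and Lemma \ref{lemma:almost}(1), every conjugate $w$ of $w_{n+1}$ over $K_n$ has $v(w-w_{n+1})\geq\epsilon=1/(3q)$. Let $R_n$ be the quotient of $\op_n$ by the elements of valuation at least $\epsilon$; it is a truncated polynomial ring over $\kp$ in $w_n$. The $q$-th power map of $R_{n+1}$ is induced by the norm to $K_n$, so it is a surjection onto $R_n$. The inverse limit $R$ is a power series ring in one variable over $\kp$.

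Consider the local homomorphism
$$\kp[\![x,y]\!]\to R,\qquad A\mapsto\big((\Theta^nA)(\pi_n,\rho_n)\big)_n.$$
Here $\Theta$ is an automorphism, because $m=1$, so neither $x$ nor $y$ maps to $0$. Hence $R$ is finite over $\kp[\![x]\!]$, and the kernel is generated by an irreducible $\bar\Phi$ prime to $xy$. The automorphism group of $\kp[\![x,y]\!]$ is profinite, so $\Theta^\nu$ is defined and continuous for $\nu\in\zhat$. Let $\bar\Phi_\nu$ be the distinguished polynomial associate to $\Theta^\nu\bar\Phi$. Its degree does not depend on $\nu$, property (a) is clear, and $v_n(\bar\Phi_n)\geq\epsilon$.

The image of $E_\nu$ in $E_{\nu+1}$ is the field of $q$-th powers, so (b) says that $x$ is not a $p$-th power in $E_{\nu+1}$. Since $\Theta^{\nu+1}$ carries $E_0$ onto $E_{\nu+1}$ and $\kp(\!(x)\!)$ onto itself, it is enough to check this in $E_0$. If it failed, every element of $\kp[\![x]\!]$ would be a $p$-th power in $R$. Applying this to $\Theta^{-n}(x)$ shows that $\pi_n$ would be a $p$-th power in $R_n$. Then $v(P_n'(w_n))\geq\epsilon-1/e_n$, contrary to Lemma \ref{lemma:almost}(2).
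\end{proof}

\section{Generic sequences and formal groups}\label{sec:generic}

In this section we show that if the pair of sequences is generic, then $f$ and $g$ have formal groups at the boundary and $m=1$.

The substitution $x\mapsto f(x)$ is an isometric endomorphism of $\cE$, and Taylor expansion $x\mapsto x+s$ is a homomorphism $\op_\cE\to\op_\cE[\![s]\!]$. Write $\ell_x$ and $M_x$ for $\ell_f$ and $M_f$, so that such substitutions in the coefficients can be shown in the subscript. The series attached to $g$, with $y$ as the variable, are $\ell_y$ and $M_y$. For any series $A$ put $A_x(t)=A(x+t)-A(x)$.

\begin{lemma}\label{lemma:log}
The limit defining $\ell_x$ exists, uniformly on each disc $|t|\leq r<1$, and $\ell_x'\in1+t\op_\cE[\![t]\!]$. We have
\begin{equation}\label{eq:log}
\ell_{f(x)}\circ f_x=f'(x)\ell_x\qquad\mathrm{and}\qquad \ell_x(s+t)-\ell_x(s)=\ell_x'(s)\,\ell_{x+s}(t).
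\end{equation}
The series $\ell_x$ is unbounded on $|t|<1$; its zeros there are simple and are the zeros of the $(f^{\circ j})_x$. If $M_x$ is integral, then it has finite height, $f_x$ is a homomorphism $M_x\to M_{f(x)}$, and $t\mapsto M_x(s,t)-s$ is an isomorphism $M_x\to M_{x+s}$.
\end{lemma}

\begin{proof}
The series $U_x(t)=f'(x+t)/f'(x)$ lies in $1+t\op_\cE[\![t]\!]$, and the derivative of $(f^{\circ j})_x(t)/(f^{\circ j})'(x)$ is $\prod_{i<j}U_{f^{\circ i}(x)}\big((f^{\circ i})_x(t)\big)$. Because $\varpi\mid f'$, we have $(f^{\circ i})_x\in(\varpi,t)^{i+1}$. So the product converges $(\varpi,t)$-adically. Integrating gives the first assertion, and (\ref{eq:log}) follows by passing to the limit.

By (\ref{eq:log}), $t$ is a zero of $\ell_x$ if and only if $(f^{\circ j})_x(t)$ is a zero of $\ell_{f^{\circ j}(x)}$. The points $(f^{\circ j})_x(t)$ tend to $0$, while the latter series has no zero with $v(p)/(p-1)<v(t)<\infty$. This identifies the zeros. They are simple because $\ell_x'$ is a unit. The series $(f^{\circ j})_x$ has $q^j$ distinct zeros, so $\ell_x$ has infinitely many. It is unbounded since $\cE$ is discretely valued.

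If $M_x$ were integral with $[p]\equiv0$ mod $\varpi$, then $p\ell_x=\ell_x\circ[p]$ would be bounded. The last two assertions follow from (\ref{eq:log}).
\end{proof}

\subsection{Proof that $M_f$ is integral}
For the rest of the section assume that the pair is generic. The sets $\{n\mid v_n(A)<\epsilon\}$, for $A\neq0$ and $0<\epsilon\leq1$, are infinite and form a filter base. Choose a nonprincipal ultrafilter $\mathcal U$ containing them. Let $\Omega$ be the ring of bounded sequences in $F^\mathrm{alg}$ modulo those that tend to $0$ along $\mathcal U$. With $v((z_n))=\lim_{\mathcal U}v(z_n)$, it is a complete algebraically closed field. Denote its ring of integers and maximal ideal by $\op_\Omega$ and $\ip_\Omega$, and the supremum norm on $|t|\leq r$ by $\|\cdot\|_r$.

By the choice of $\mathcal U$, the map $A\mapsto(A(\pi_n,\rho_n))_n$ is isometric for the $\varpi$-adic valuation of $\op[\![x,y]\!]$. We use it to regard the completed fraction field $\cB$ of $\op[\![x,y]\!]$ as a subfield of $\Omega$, with $x=(\pi_n)$ and $y=(\rho_n)$. For $s\in\ip_\Omega$, the substitution $(x,y)\mapsto(x+s,y)$ is another isometric embedding of $\cB$, inducing the same map on residue fields. Formula (\ref{eq:log}) holds for such $s$, and $\|\ell_{x+s}\|_r=\|\ell_x\|_r$.

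Let $P,Q\in t\op_\Omega[\![t]\!]$ be the series defined coefficientwise by $P_n(w_n+t)-\pi_n$ and $Q_n(w_n+t)-\rho_n$. Both are invertible by Lemma \ref{lemma:almost}(2). Put
$$h=Q\circ P^{\circ-1}.$$

\begin{lemma}\label{lemma:h}
There is a $c\in\op_\Omega^\times$ with $\ell_y\circ h=c\,\ell_x$.
\end{lemma}

\begin{proof}
Let $t\in\ip_\Omega$ be a zero of $(f^{\circ j})_x$. Factoring $f^{\circ j}-\pi_{n-j}$ shows that $t=(\sigma_n\pi_n-\pi_n)$ for some embeddings $\sigma_n$ of $K_n$ over $K_{n-j}$. By Lemma \ref{lemma:almost}(1), $s=(\sigma_nw_n-w_n)$ lies in $\ip_\Omega$. Now $P(s)=t$, so $h(t)=Q(s)=(\sigma_n\rho_n-\rho_n)$. This is a zero of $(g^{\circ j})_y$, because $\sigma_n$ fixes $\rho_{n-j}$. By symmetry, $\ell_y\circ h$ and $\ell_x$ have the same zeros, all simple.

Their quotient $V$ is analytic without zeros on the open disc. So $|V|$ is constant and $V'$ is bounded. Then $V'\ell_x=(\ell_y\circ h)'-V\ell_x'$ is bounded. As $\|\cdot\|_r$ is multiplicative and $\ell_x$ is unbounded, $V'=0$. Thus $V=h'(0)$.
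\end{proof}

\begin{lemma}\label{lemma:growth}
Let $\tau\in\op_\Omega[\![t]\!]$ be congruent to $t$ mod $\ip_\Omega$ coefficientwise. If $\ell_x\circ\tau=\alpha\ell_x+\beta$ with $\alpha,\beta\in\Omega$, then $\alpha=1$.
\end{lemma}

\begin{proof}
Write $\tau=t+\eta$, and fix $j$. For $r$ close to $1$ we have $\|\eta\|_r\leq r^{q^j}=\|(f^{\circ j})_x\|_r$. By the second formula of (\ref{eq:log}), $(\alpha-1)\ell_x(t)+\beta=\ell_x'(t)\,\ell_{x+t}(\eta(t))$. With the first formula, this gives
$$|\alpha-1|\,\|\ell_x\|_r\leq\|\ell_x\|_{r^{q^j}}=|(f^{\circ j})'(x)|\,\|\ell_x\|_r\leq|\varpi|^j\,\|\ell_x\|_r .$$
Now let $j\to\infty$.
\end{proof}

\begin{prop}\label{prop:integral}
If the pair is generic, then $f$ and $g$ have formal groups at the boundary.
\end{prop}

\begin{proof}
Let $\cC\subseteq\Omega$ be the completed algebraic closure of $\cB$. We first show that $c\in\cC$. Write $\ell_y^{\circ-1}(X\ell_x(t))=\sum T_j(X)t^j$ with $T_j\in\cB[X]$, so that $h=\sum T_j(c)t^j$. If $c\notin\cC$, choose $c'\neq c$ closer to $c$ than any element of $\cC$ is. Factoring $T_j$ over $\cC$ gives $T_j(c')\in T_j(c)(1+\ip_\Omega)$. So $h_1=\sum T_j(c')t^j$ is integral and congruent to $h$. Then $\tau=h^{\circ-1}\circ h_1$ satisfies $\ell_x\circ\tau=(c'/c)\ell_x$, contrary to Lemma \ref{lemma:growth}. Therefore $c$ and the coefficients of $h$ lie in $\cC$.

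Let $s\in\ipalg$. The embedding $\cB\to\cB(s)$ given by $(x,y)\mapsto(x+s,y)$ extends to an isometric embedding $\sigma:\cC\to\cC$. After composing with an element of $\Gal(\cB^\mathrm{alg}/\cB)$, we may assume that $\sigma$ is the identity on the residue field. Then $\sigma(h)$ is congruent to $h$, and $\ell_y\circ\sigma(h)=\sigma(c)\ell_{x+s}$. Put $\tau=s+\sigma(h)^{\circ-1}\circ h$. By (\ref{eq:log}),
$$\ell_x\circ\tau=\ell_x(s)+\frac{c\,\ell_x'(s)}{\sigma(c)}\,\ell_x .$$
By Lemma \ref{lemma:growth} the fraction equals $1$.

On the other hand, (\ref{eq:log}) gives $M_x(s,t)=s+\ell_{x+s}^{\circ-1}\big(\ell_x(t)/\ell_x'(s)\big)$ for a variable $s$. So the coefficient of each $t^j$ in $M_x$ lies in $\op_\cE[\![s]\!][1/p]$, and its value at $s\in\ipalg$ is the corresponding coefficient of $\tau$, which is integral. Letting $v(s)\to0$, we see that it lies in $\op_\cE[\![s]\!]$. The same holds for $g$ by symmetry.
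\end{proof}

\subsection{The formal group when $m>1$}
Extend $\Theta$ to an endomorphism of a separable closure $E$ of $\kp(\!(x)\!)$. It multiplies the valuation $\ord=\ord_x$ by $m$. Taking $q$-th roots in the homomorphism $\bar f_x:\bar M_x\to\bar M_{f(x)}$ shows that
\begin{equation}\label{eq:iso}
\varphi_x:\bar M_x\to\Theta(\bar M_x)\quad\text{is an isomorphism over }\kp(\!(x)\!).
\end{equation}
When $m>1$, this is a severe constraint.

We recall the classification of formal groups of finite height $k$; see \cite[Chapter III]{Frohlich}. Over a separably closed field of characteristic $p$, each is isomorphic to a formal group $H$ over $\fp$ with $[p]_H(t)=t^{p^k}$. An automorphism of $H$ over any domain commutes with $t^{p^k}$, so it has coefficients in $\mathbb F_{p^k}$. The group $\Aut(H)$ is the unit group of the maximal order of a $p$-adic division algebra, so its finite subgroups have bounded order.

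\begin{prop}\label{prop:tame}
Suppose $f$ has a formal group at the boundary and $m>1$. Then $p\nmid m$.
\end{prop}

\begin{proof}
Choose an isomorphism $\omega=\sum_{j\geq1}\omega_jt^j:H\to\bar M_x$ over $E$. By (\ref{eq:iso}),
\begin{equation}\label{eq:mahler}
\varphi_x\circ\omega=\Theta(\omega)\circ\alpha\qquad\text{for some }\alpha\in\Aut(H).
\end{equation}
We have $\ord(\omega_j)\geq1$ for all $j$. Indeed, if this holds for smaller indices, the coefficient of $t^j$ in (\ref{eq:mahler}) shows that $\varphi'\omega_j-\alpha'(0)^j\Theta(\omega_j)$ has order at least $m$. But if $\beta=\ord(\omega_j)<1$, then $\ord(\varphi'\omega_j)\geq m-1+\beta>m\beta$, and that element has order $m\beta<m$. So $\mu=\inf_j\ord(\omega_j)\geq1$, and $\omega$ converges on the maximal ideal $\ip_\bC$ of $\bC$.

The substitution $x\mapsto x+\omega(s)$ extends, by Hensel's lemma, to a homomorphism $\cT:E\to E[\![s]\!]$ that is the identity mod $s$. For $A\in\kp(\!(x)\!)$, Taylor's formula shows that
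\begin{equation}\label{eq:taylor}
\text{the coefficients of $\cT(A)-A$ have order at least }\ord(A)+\mu-1.
\end{equation}
We also have
\begin{equation}\label{eq:flat}
\sum_j\cT(\omega_j)t^j=\omega(s+_Ht)-\omega(s).
\end{equation}
For by Lemma \ref{lemma:log} both sides are isomorphisms $H\to\cT(\bar M_x)$ over $E[\![s]\!]$. They differ by an automorphism of $H$, which does not involve $s$, and they agree at $s=0$.

We claim that $\omega$ has finitely many zeros in $\ip_\bC$. Let $z$ be one. By (\ref{eq:taylor}) and (\ref{eq:flat}), $\cT$ maps the field $\kp(\!(x)\!)[\omega_1,\omega_2,\dots]$ to series with bounded coefficients. Evaluating them at $s=z$ gives an embedding of this field in $\bC$, which fixes $\kp(\!(x)\!)$ because $\omega(z)=0$. So by (\ref{eq:flat}), $\omega(z+_Ht)$ is an isomorphism $H\to\bar M_x$, and therefore equals $\omega\circ\gamma^{\circ-1}$ for some $\gamma\in\Aut(H)$. Let $\Gamma$ be the group of all maps $t\mapsto z+_H\gamma(t)$, with $z\in\ip_\bC$ and $\gamma\in\Aut(H)$, that leave $\omega$ invariant. We have shown that evaluation at $0$ maps $\Gamma$ onto the set of zeros. It is injective because $\omega'(0)\neq0$. The elements with $\ord(z)\geq\epsilon$ therefore form a finite subgroup, for each $\epsilon>0$. As $H(\ip_\bC)$ has no torsion, this subgroup embeds in $\Aut(H)$. So its order is bounded independently of $\epsilon$, proving the claim.

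By the Newton polygon, the infimum $\mu$ is attained. Choose $\lambda\in E$ of order $\mu$, and let $\tilde\omega\neq0$ be the reduction of $\omega/\lambda$, a series over $\overline{\mathbb F}_p$. Suppose $\mu>1$. Let $B$ be the minimal polynomial of $\omega_j$ over $\kp(\!(x)\!)$. Its roots have order at least $\mu$, so $\lambda^{-\deg B}B(\lambda X)$ is monic and integral. By (\ref{eq:taylor}), $\lambda^{-\deg B}\cT(B)(\lambda X)$ has the same reduction. The reduction of $\cT(\omega_j)/\lambda$, an element of $\overline{\mathbb F}_p[\![s]\!]$, is a root of this polynomial and so is constant. Now (\ref{eq:flat}) gives $\tilde\omega(s+_Ht)=\tilde\omega(s)+\tilde\omega(t)$. Hence $\tilde\omega(t^{p^k})=p\tilde\omega(t)=0$, a contradiction.

So $\mu=1$, and we take $\lambda=x$. Divide (\ref{eq:mahler}) by $\varphi=\Theta(x)$ and reduce. The left side becomes $(1+\tilde\omega)^m-1$, and the right side has the same order in $t$ as $\tilde\omega$. This forces $p\nmid m$.
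\end{proof}

\begin{lemma}\label{lemma:multiplicative}
Suppose in addition that $\bar f$ is a monomial. Then $\bar M_x(xS,xT)=x(S+T+ST)$.
\end{lemma}

\begin{proof}
Put $G(S,T)=\bar M_x(xS,xT)/x$. By (\ref{eq:iso}), $(1+T)^m-1$ is an isomorphism $G\to\Theta(G)$. Suppose the coefficients of $G$ of total degree less than $j$ lie in $\kp$. Then each coefficient $A$ of degree $j$ satisfies $mA-m^j\Theta(A)\in\kp$. Since $\Theta$ multiplies orders by $m>1$ and $p\nmid m$, this shows first that $A$ has no pole, and then that $A=A(0)$. So $G$ is defined over $\kp$. By Lemma \ref{lemma:log}, applied with $s=xS$, the series $T\mapsto(G(S,T)-S)/(1+S)$ is then an automorphism of $G$ over $\kp[\![S]\!]$. As $G$ has finite height, it does not involve $S$. Setting $S=0$ shows that it is the identity.
\end{proof}

\subsection{Proof that $m=1$}

\begin{prop}\label{prop:m}
If the pair is generic, then $m=1$.
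\end{prop}

\begin{proof}
Suppose $m>1$. Then $p\nmid m$ by Propositions \ref{prop:integral} and \ref{prop:tame}. Write $\varphi=c_0x^mU$ with $U(0)=1$, and form the B\"ottcher coordinate $B=x\prod_{i\geq0}\Theta^i(U)^{1/m^{i+1}}$. It satisfies $\Theta(B)=c_0B^m$, that is, $B\circ\bar f=c_0^qB^d$. Conjugate $f$ by a lift of $B$, transport $\{\pi_n\}$ accordingly, and do likewise for $g$. This preserves all our hypotheses, so we may assume that $\bar f$ and $\bar g$ are monomials.

By Lemma \ref{lemma:h}, $h$ is an isomorphism $M_x\to M_y$. By Lemma \ref{lemma:multiplicative}, the reduction of $h(xT)/y$ is an automorphism of the multiplicative formal group, so it is $(1+T)^\lambda-1$ for some $\lambda\in\zp^\times$. Since $h\circ P=Q$,
\begin{equation}\label{eq:power}
(1+P(t)/x)^\lambda\equiv1+Q(t)/y\quad\mathrm{mod}\;\ip_\Omega .
\end{equation}
Define elements of $1+T\kp[\![w,T]\!]$ by
$$A_n=\bar P_n(w+wT)/\bar P_n(w),\qquad B_n=\bar Q_n(w+wT)/\bar Q_n(w).$$
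Recall that $\op_n/\varpi=\kp[w_n]/(w_n^{e_n})$. So (\ref{eq:power}) says that for each $J$ there is an $\epsilon>0$ with
\begin{equation}\label{eq:powern}
A_n^\lambda\equiv B_n\quad\mathrm{mod}\;(T^J,w^{\lceil\epsilon e_n\rceil})
\end{equation}
for all $n$ in some set belonging to $\mathcal U$. Setting $w=0$ gives $(1+T)^{a\lambda}\equiv(1+T)^b$ mod $T^J$ for all $J$, so $a\lambda=b$. Let $r=|\kp|-1$ and
$$Z_n=(\bar Q_n^a/\bar P_n^b)^r\in1+w\kp[\![w]\!],\qquad i_n=\ord_w(Z_n-1).$$
By (\ref{eq:powern}), $Z_n(w+wT)\equiv Z_n(w)$ modulo the same ideal. If $i_n<\epsilon e_n$, the coefficient of $w^{i_n}$ gives
\begin{equation}\label{eq:divisible}
(1+T)^{i_n}\equiv1\quad\mathrm{mod}\;T^J .
\end{equation}

We now compute $i_n$. The one-unit $z_n=(\rho_n^a/\pi_n^b)^r$ is congruent to $Z_n(w_n)$ modulo elements of valuation at least $1/2$. Since $\bar f$ and $\bar g$ are monomials, $z_{n+1}^d\equiv z_n$ in the same sense. By genericity, applied to $y^{ar}-x^{br}$, there is an arbitrarily large $n_0$ with $v(z_{n_0}-1)<1/2$. As $z^d-1\equiv(z^m-1)^q$ mod $p$ and $p\nmid m$, we get $v(z_{n+1}-1)=v(z_n-1)/q$ for $n\geq n_0$. Therefore
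$$i_n=e_nv(z_n-1)=m^{n-n_0}i_{n_0}.$$
So $i_n/e_n\to0$, while the largest power of $p$ dividing $i_n$ stays fixed. Taking $J$ greater than that power contradicts (\ref{eq:divisible}).
\end{proof}

\section{Proof of main result}\label{sec:proof}

\begin{proof}[Proof of the Main Theorem]
Assume first that the $K_n/F$ are totally ramified. If the pair is not generic, Propositions \ref{prop:nongeneric} and \ref{prop:lift} give a periodic family $\{\Phi_\nu\}$. If it is generic, then $m=1$ by Proposition \ref{prop:m}, and Propositions \ref{prop:pure} and \ref{prop:lift} give a family $\{\Phi_\nu\}$. In this case $M_f$ and $M_g$ are integral of finite height, by Proposition \ref{prop:integral} and Lemma \ref{lemma:log}. In both cases the $\Phi_\nu$ are irreducible because their reductions are, and their bidegrees are bounded because $\zhat$ is compact.

In general we obtain these conclusions over a finite unramified extension $\op'$ of $\op$. The series $M_f$ and $M_g$ are not affected by the extension. Replace $\Phi_n$ by a generator of the prime ideal $\Phi_n\op'[\![x,y]\!]\cap\op[\![x,y]\!]$. It divides the norm of $\Phi_n$, so the bidegrees stay bounded, and vanishing, divisibility and periodicity are preserved.

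Finally, suppose that $M_f$ is integral and $f'$ has no zero in $\ipalg$. Then $f'/f'(0)$ is a unit of $\op[\![x]\!]$, and the product in the proof of Lemma \ref{lemma:log} shows that $\ell_x'\in\op[\![x,t]\!]$. So the coefficients of $M_x$ lie in $\op[\![x]\!][1/p]\cap\op_\cE=\op[\![x]\!]$. Set $x=0$ in the homomorphism $f_x:M_x\to M_{f(x)}$. It becomes the endomorphism $f$ of the formal group $M_0$ over $\op$.
\end{proof}

It remains to prove the other statements of the introduction.

\begin{lemma}\label{lemma:mult}
Let $f,g\in\cS$. If $(f,g)$ has a periodic curve, then $f'(0)^i=g'(0)^j$ for some $i,j>0$.
\end{lemma}

\begin{proof}
Suppose $\Phi\mid\Phi(f^{\circ r},g^{\circ r})$. The forward orbit of a zero of $\Phi$ tends to the origin, so $\Phi(0,0)=0$. The curve has finitely many formal branches there, none of them an axis, and $(f^{\circ r},g^{\circ r})$ maps each into another. After enlarging $r$, one branch is mapped into itself. Let $(X(t),Y(t))$ be its normalization. Then $f^{\circ r}\circ X=X\circ G$ and $g^{\circ r}\circ Y=Y\circ G$ for some series $G$ without constant term. So $f'(0)^r$ and $g'(0)^r$ are positive powers of $G'(0)$.
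\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:separable}]
For large $n$, $\delta_n=v(f'(\pi_n))$ equals $\ord_x(\bar f')v(\pi_n)$, which decreases geometrically. Choose $n_0$ with $\pi_{n_0}\neq0$ and $\sum_{n>n_0}\delta_n<1/3$. Put $\rho_{n_0}=\pi_{n_0}$, and define the earlier $\rho_n$ by applying $g$. Suppose $F(\rho_n)=K_n$ and $v(\rho_n-\pi_n)\geq1-\sum_{n_0<i\leq n}\delta_i$. The same bound holds for $v(g(\pi_{n+1})-\rho_n)$, and it exceeds $2\delta_{n+1}=2v(g'(\pi_{n+1}))$. Hensel's lemma gives a root $\rho_{n+1}\in K_{n+1}$ of $g-\rho_n$ satisfying the bound for $n+1$. Applied to $f-\pi_n$ at $\rho_{n+1}$, it shows that $\pi_{n+1}\in F(\rho_{n+1})$. The last assertion follows from Lemma \ref{lemma:mult}.
\end{proof}

If $f\in\cS$ and $f'(0)\neq0$, there is a unique $L_f\in x+x^2F[\![x]\!]$ with $L_f\circ f=f'(0)L_f$, and the series without constant term that commute with $f$ are the $L_f^{\circ-1}(cL_f)$; see \cite[\S1]{Lubin}.

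\begin{proof}[Proof of Corollary \ref{cor:trees}]
Given $h$ and $u$, the stated formula defines a bijection $\iota$ with the required properties. Conversely, suppose $\iota$ is given. Take an $f$-consistent sequence with $\pi_0=0\neq\pi_1$, and put $\rho_n=\iota(\pi_n)$. Then $\rho_0=0\neq\rho_1$ and $F(\pi_n)=F(\rho_n)$. By Eisenstein's criterion $K_n/F$ is totally ramified, $\pi_n$ and $\rho_n$ are uniformizers, and the roots of $f^{\circ n}/f^{\circ(n-1)}$ are the conjugates of $\pi_n$. We may take $w_n=\pi_n$.

Let $\{\Phi_\nu\}$ be the family constructed in the proof of the Main Theorem. The order of $\bar\Phi_n(x,\bar Q_n(x))$ tends to infinity. Passing to a subsequence along which $n$ converges in $\zhat$ and $\bar Q_n$ converges, we find that some $\bar\Phi_\nu$ has a root in $\kp[\![x]\!]$. So $N=1$. Writing $\Phi_\nu=y-h_\nu(x)$, we have
$$h_\nu\circ f=g\circ h_{\nu+1}\qquad\mathrm{and}\qquad h_n(\pi_n)=\rho_n .$$
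The constants $h_\nu(0)=g^{\circ j}(h_{\nu+j}(0))$ are divisible by every power of $\varpi$, so they vanish. Since $v(\pi_n)=v(\rho_n)$ and $v(f'(0))=v(g'(0))$, every $h_\nu$ with $\nu\in\z$ is invertible.

Write $L_g\circ h_\nu\circ L_f^{\circ-1}=\sum_jc_{\nu,j}x^j$. Then $c_{\nu+1,j}=c_{\nu,j}f'(0)^j/g'(0)$. For fixed $j$ the $c_{\nu,j}$ are bounded, so letting $\nu\to-\infty$ shows that they vanish for $j\geq2$. Thus $h_\nu=L_g^{\circ-1}\big(c\,(f'(0)/g'(0))^\nu L_f\big)$ for a constant $c$. Put $h=h_0$ and $u=h_1^{\circ-1}\circ h_0$. Then $u$ commutes with $f$, we have $g=h\circ u\circ f\circ h^{\circ-1}$, and $h_n=h\circ u^{\circ-n}$. The series $h_n$ agrees with $\iota$ at $\pi_n$, hence at its conjugates.
\end{proof}

\begin{cor}\label{cor:lubin}
Suppose the iterates of $f\in\cS$ have simple roots, and $f$ commutes with a nontorsion invertible $u\in x\op[\![x]\!]$. Then $f$ and $u$ are endomorphisms of a formal group over $\op$.
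\end{cor}

\begin{proof}
The series $u$ permutes the finitely many zeros of $f'$. The periodic points of $u$ lie in $\Lambda_f$ by \cite[Proposition 3.2]{Lubin}, so a zero of $f'$ would be a multiple root of an iterate. Hence $f'$ has no zero, and in particular $\bar f'=0$. Apply the Main Theorem to $g=u\circ f$ and $\rho_n=u^{\circ-n}(\pi_n)$. The unit $u'(0)$ is not a root of unity, so by Lemma \ref{lemma:mult} there is no periodic curve. Thus $f$ is an endomorphism of a formal group over $\op$. Its logarithm is $L_f$, so $u$ is an endomorphism too.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:galois}]
Take an $f$-consistent sequence with $\pi_0=0\neq\pi_1$, so that $\pi_n$ is a uniformizer of $K_n$ and $F(\Lambda_f)=\bigcup K_n$. Suppose $\bar f'\neq0$. For large $n$ the Newton polygon of $f(\pi_{n+1}+t)-\pi_n$, measured by $v_{K_{n+1}}$, has the same descending part as that of $\bar f(x+t)-\bar f(x)$. So these extensions $K_{n+1}/K_n$ all have the same Herbrand function. It is the identity up to its first vertex, where its slope drops by a factor $j>1$. The Herbrand function of $K_{n+r}/K_n$ is its $r$-th iterate, whose slope drops there by $j^r$. But in a totally ramified Galois extension each such factor is the index of one ramification group in the preceding one, and is at most $|\kp|$ \cite[Chapter IV]{Serre}. So $\bar f$ is inseparable.

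For $\sigma\in\Gal(F(\Lambda_f)/F)$, the assignment $\pi_n\mapsto\sigma\pi_n$ extends to a Galois-equivariant bijection of $\Lambda_f$ commuting with $f$. Apply Corollary \ref{cor:trees} with $g=f$. Here $u'(0)=1$, so $u$ is the identity, and we get an invertible $h_\sigma$ commuting with $f$ such that $h_\sigma(\pi_n)=\sigma\pi_n$ for all $n$. The $h_\sigma$ commute with one another, so $\sigma\tau\pi_n=h_\tau(h_\sigma(\pi_n))=h_\sigma(\tau\pi_n)=\tau\sigma\pi_n$. Thus the Galois group is abelian and $\sigma$ acts on all of $\Lambda_f$ as $h_\sigma$. There are infinitely many $h_\sigma$, each is determined by its linear coefficient, and $\op$ has finitely many roots of unity. So some $h_\sigma$ is nontorsion. The iterates of $f$ have simple roots, because $f'/\varpi$ is a unit, and Corollary \ref{cor:lubin} applies.
\end{proof}

\end{document}
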